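\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Wf}{W^{\mathrm f}}
\newcommand{\Wa}{W^{\mathrm a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}

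\begin{document}

\title[Implosion for the M\"uller-Israel-Stewart equations]{Implosion and naked singularities for the M\"uller-Israel-Stewart equations of relativistic viscous fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the M\"uller-Israel-Stewart equations with bulk viscosity in $3+1$ dimensions. We prove that smooth, localized perturbations of constant states can implode: the energy density becomes infinite at a single point in finite time, while the solution stays smooth elsewhere and remains strictly causal. The viscosity is not assumed to be small or of lower order. The viscous pressure may blow up as fast as the energy density, and may even account for the entire pressure. The result holds with and without baryon number. We also couple the fluid to Einstein's equations and show that, for power-law transport coefficients, smooth asymptotically flat data can form a naked singularity.
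\end{abstract}

\maketitle

\section{Introduction}

Viscosity is an essential ingredient in the modeling of the quark-gluon plasma, and bulk viscosity is expected to matter in neutron star mergers \cite{Alford,RZ}. In a relativistic setting it has to be introduced without creating signals faster than light. The most widely used way of doing so goes back to M\"uller, Israel, and Stewart \cite{Mu,IS}, see also \cite{DNMR}. In their theory the viscous stresses are independent fields that relax to their Navier-Stokes values in a finite time.

The mathematical study of the nonlinear equations is recent. With bulk viscosity only, causality and local well-posedness were established in \cite{BDN}, with or without coupling to gravity; shear viscosity is treated in \cite{CSBDN}. Disconzi, Hoang, and Radosz \cite{DHR} then showed that smooth solutions can break down in finite time. Their argument is by contradiction and leaves two possibilities: a singularity forms, or the fluid leaves the set of causal states. They asked what the nature of the breakdown is. In particular they asked whether a singularity must be a shock, since for other singularities there is little hope of continuing the solution in a physically meaningful way.

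Later work has addressed shocks and the loss of causality. Blow-up of the gradient of bounded solutions was proved in plane symmetry \cite{Ba,Be}, and the evolution into acausal states was studied in \cite{Ga}. These results leave open whether a causal viscous fluid can concentrate without bound.

For perfect fluids this can happen, and the phenomenon is called implosion. Smooth implosions of the classical Euler equations were found by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}. Their relativistic counterparts were found by Shao, Wei, and Zhang \cite{SWZ1}. The classical implosions persist for the Navier-Stokes equations in regimes where the viscous stress is negligible compared with the pressure near the singularity \cite{MRRS,BCG,CLZ}. For the transport coefficients that are natural at high temperature, a M\"uller-Israel-Stewart fluid is not in such a regime: rapid compression produces a viscous pressure comparable to the energy density. We show that the fluid can implode nevertheless.

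\begin{quotation}
\textbf{Main result (precise statements are Theorems \ref{T:main} and \ref{T:naked}):} Consider the M\"uller-Israel-Stewart equations with bulk viscosity, with constitutive laws that behave like powers of the density at high density, as in Assumption \ref{A:main}. There are smooth data, equal to an equilibrium state outside a small ball, for which the energy density becomes infinite at one point in finite time. The velocity stays bounded, and the sound speed stays away from zero and from the speed of light. For power-law fluids coupled to Einstein's equations, such a singularity can form from smooth asymptotically flat data and be visible from infinity.
\end{quotation}

The mechanism is as follows. Near the singularity the fluid is compressed faster than it can relax. Under such compression the ratio of the viscous pressure to the energy density has a fixed point. At that fixed point the viscous fluid moves exactly like a perfect fluid with a \emph{different} equation of state, determined by the viscosity. We take the implosion of this auxiliary perfect fluid as the leading term and treat relaxation and gravity as corrections.

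Section \ref{S:setting} contains the equations, the assumptions, the statements, and a discussion of what they do and do not show. Theorem \ref{T:main} is proved in Section \ref{S:proof}. Naked singularities are the subject of Section \ref{S:naked}.

\section{Setting and statement of the results}\label{S:setting}

\subsection{The equations of motion}

Let $g$ be a Lorentzian metric of signature $(-+++)$. The fluid is described by its energy density $\rho$, baryon density $n$, bulk viscous pressure $\Pi$, and future-directed unit timelike velocity $u$. With $\Delta_{\alpha\beta}=g_{\alpha\beta}+u_\alpha u_\beta$, its energy-momentum tensor is
\[
T_{\alpha\beta}=\rho u_\alpha u_\beta+(p+\Pi)\Delta_{\alpha\beta}.
\]

\begin{definition}
The \emph{M\"uller-Israel-Stewart equations} are
\begin{equation}\label{E:MIS}
\begin{aligned}
&u^\alpha\nabla_\alpha\rho+(\rho+p+\Pi)\nabla_\alpha u^\alpha=0,\\
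&(\rho+p+\Pi)u^\beta\nabla_\beta u_\alpha+\Delta_\alpha^\beta\nabla_\beta(p+\Pi)=0,\\
&u^\alpha\nabla_\alpha n+n\nabla_\alpha u^\alpha=0,\\
&\tau_0u^\alpha\nabla_\alpha\Pi+\Pi+\lambda\Pi^2+\zeta\nabla_\alpha u^\alpha=0.
\end{aligned}
\end{equation}
The pressure $p$, bulk viscosity $\zeta$, relaxation time $\tau_0>0$, and coefficient $\lambda$ are given smooth functions of $\rho,n>0$. If none of them depends on $n$, the third equation decouples and may be dropped. This is the \emph{baryon-free case}.
\end{definition}

These are the equations of \cite{DHR}. Either $g$ is the Minkowski metric, which we indicate by $G=0$, or it solves Einstein's equations
\begin{equation}\label{E:Einstein}
\operatorname{Ric}_{\alpha\beta}-\tfrac12(\operatorname{tr}_g\operatorname{Ric})\,g_{\alpha\beta}=8\pi G\,T_{\alpha\beta},\qquad G>0.
\end{equation}

\begin{notation}
We write $r=|x|$ and $R=(t^2+r^2)^{1/2}$ for $(t,x)\in\R^{1+3}$. In an orthonormal frame, $u=(u^0,\bu)$ with $u^0=(1+|\bu|^2)^{1/2}$. The singularity will be placed at $t=0$, $x=0$. A field is \emph{radial} if it is $O(3)$-equivariant. It is \emph{flat} at the origin if all its derivatives are $O(R^j)$ for every $j$. We write $A\asymp B$ if $A/B$ lies between two positive constants.
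\end{notation}

\subsection{Admissible solutions}

The sound speed $c_s$ of \eqref{E:MIS} is given by
\[
c_s^2=\del_\rho p+\frac{n\del_np+\zeta/\tau_0}{\rho+p+\Pi},
\]
and the equations are causal when $0<c_s^2<1$ \cite{BDN}.

\begin{definition}
The set $\cP$ of \emph{physical states} consists of all $(\rho,n,\Pi)$ with $\rho>0$, $n>0$, $\rho+p+\Pi>0$, and $0<c_s^2<1$. A solution or a data set is \emph{admissible} if its values lie in $\cP$.
\end{definition}

\subsection{The high-density regime}

Fix constants $a,b\ge0$ with $a+b>0$ and $b<2(1-a)$. They will be the limits of $p/\rho$ and $\zeta/(\tau_0\rho)$. Let $\kappa\in(0,1)$ be the positive root of
\begin{equation}\label{E:kappa}
(\kappa-a)(1+\kappa)=b.
\end{equation}
Strict causality of the equilibrium states at infinite density means $b<1-a^2$, which implies $b<2(1-a)$. So the upper bound on $b$ excludes no such causal fluid. Set
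\[
z=\log n-\frac{\log\rho}{1+\kappa}.
\]
Regard a function $F(\rho,n)$ as a function of $(\rho,z)$. We say that it has \emph{degree at most $\gamma$} if there are $\gamma\ge\gamma_0>\gamma_1>\dots\to-\infty$ and smooth functions $F_j$ such that, for all $J,k,l\ge0$,
\[
(\rho\del_\rho)^k\del_z^l\Big(F-\sum_{j<J}\rho^{\gamma_j}F_j(z)\Big)=O(\rho^{\gamma_J})\qquad\text{as }\rho\to\infty,
\]
locally uniformly in $z$.

\begin{assumption}\label{A:main}
\leavevmode
\begin{enumerate}
\item[(A1)] $p-a\rho$ and $\zeta/\tau_0-b\rho$ have degree at most $1-\epsilon$, for some $\epsilon>0$.
\item[(A2)] $1/\tau_0$ and $\lambda\rho/\tau_0$ have degree at most $1/2$.
\end{enumerate}
\end{assumption}

The states with $z=0$, $p+\Pi=\kappa\rho$, and $\rho$ large are physical, because $c_s^2$ tends to $a+b/(1+\kappa)=\kappa$ along them. Let $\cP_\infty$ be the connected component of $\cP$ that contains them.

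\begin{remark}[Examples]
The ideal gas $p=(\gamma_{\rm ad}-1)(\rho-m_0n)$ with $1<\gamma_{\rm ad}<2$, constant $\tau_0$, $\lambda=0$, and $\zeta=n/(1+n^2)$ is of the type given as an example in \cite{DHR}. It satisfies Assumption \ref{A:main} with $a=\gamma_{\rm ad}-1$ and $b=0$. So does the baryon-free \emph{power-law fluid}
\begin{equation}\label{E:power}
p=a\rho,\qquad \tau_0=\bar\tau\rho^{-\alpha},\qquad\zeta=b\bar\tau\rho^{1-\alpha},\qquad\lambda=0,
\end{equation}
with $\bar\tau>0$ and $0\le\alpha\le\frac12$. The value $\alpha=\frac14$ is the one given by dimensional analysis when the temperature is the only scale. In both examples the physical values of $\Pi$ form a half-line for each $(\rho,n)$, so $\cP_\infty=\cP$.
\end{remark}

\subsection{Statement of the results}

\begin{theorem}[Implosion]\label{T:main}
Let $G=0$ and let Assumption \ref{A:main} hold. There is $\beta\in(0,2)$, depending only on $\kappa$, with the following property. For every $R_0>0$ and every equilibrium state $(\bar\rho,\bar n,0)\in\cP_\infty$, there are $T>0$ and a smooth admissible solution of \eqref{E:MIS} on $([-T,0]\times\R^3)\setminus\{(0,0)\}$ such that:
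\begin{enumerate}
\item[1)] $(\rho,n,\Pi,\bu)=(\bar\rho,\bar n,0,0)$ for $|x|\ge R_0$.
\item[2)] As $R\to0$,
\[
\rho\asymp R^{-\beta},\qquad n\asymp R^{-\beta/(1+\kappa)},\qquad \frac\Pi\rho\to\kappa-a,\qquad c_s^2\to\kappa.
\]
\item[3)] $\bu$ is bounded, $\rho+p+\Pi$ is bounded below by a positive constant, and $c_s^2$ stays in a compact subset of $(0,1)$.
\end{enumerate}
In particular, the smooth data at $t=-T$ lead to an infinite energy density at time $t=0$.
\end{theorem}

The proof gives an infinite-dimensional family of such solutions, most of which have no symmetry; see Proposition \ref{P:exact}. The next theorem concerns self-gravitating fluids.

\begin{theorem}[Naked singularities]\label{T:naked}
Let $G>0$, and consider the power-law fluid \eqref{E:power} with $0<b<2(1-a)$ and $0<\alpha\le\frac12$. There are smooth, admissible, spherically symmetric, asymptotically flat data for \eqref{E:MIS}--\eqref{E:Einstein} on $\Sigma\cong\R^3$ whose future development contains a smooth admissible globally hyperbolic region $\mathcal U$, with Cauchy surface $\Sigma$, such that:
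\begin{enumerate}
\item[1)] Along the central world line, $\rho$ and $\operatorname{Ric}_{\alpha\beta}\operatorname{Ric}^{\alpha\beta}$ tend to infinity in finite proper time, and $\Pi/\rho\to\kappa-a>0$.
\item[2)] The future boundary of $\mathcal U$ is an outgoing null cone $\mathcal C$ running from the singular point to infinite area radius. The solution extends smoothly across $\mathcal C$ away from the vertex, and no symmetry sphere is trapped.
\item[3)] Future null infinity is incomplete, in the following sense. Take a radial outgoing null ray in $\mathcal U$ that starts far out on $\Sigma$, and the ingoing radial null geodesics issuing from it, with initial tangents parallel along the ray. Their affine lengths in $\mathcal U$ are uniformly bounded. They cannot be prolonged in any globally hyperbolic extension of $\mathcal U$ with Cauchy surface $\Sigma$.
\end{enumerate}
\end{theorem}

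Property 3) is the notion of naked singularity used in \cite{Ch,RSR,GHJ}.

\subsection{Physical and mathematical significance of the results}

Theorem \ref{T:main} shows that the breakdown of solutions need not be a shock and need not involve any loss of causality. The solution itself becomes unbounded, so no theory of bounded weak solutions can continue it. As far as we know, this is the first such result for a relativistic viscous fluid. It includes the baryon-free case, which the method of \cite{DHR} does not reach.

When $b>0$ the viscosity enters at leading order. It fixes $\kappa$ through \eqref{E:kappa}, and hence the profile and the blow-up rate. If $a=0$, the pressure at the singularity is entirely viscous. The fixed point of $\Pi/\rho$ is of the same nature as the far-from-equilibrium attractors known for expanding flows \cite{HS}. The theorem is a statement about the equations: at such values of $\Pi/\rho$ they are being used outside the near-equilibrium regime in which they are derived.

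Naked singularities of perfect fluids with small sound speed were constructed by Guo, Had\v zi\'c, and Jang \cite{GHJ}. Theirs are self-similar solutions of the coupled system. In Theorem \ref{T:naked} the singularity is driven by the fluid, and the ratio of mass to radius tends to zero as it is approached.

We do not prove stability. Smooth self-similar implosions of the classical Euler equations are expected to be unstable, see \cite{Bi,CRS}, and we expect the same here. Theorem \ref{T:naked} therefore does not contradict cosmic censorship for generic data. We also do not treat shear viscosity, and we do not determine how the particular solutions of \cite{DHR} break down.

Finally, a word on the techniques. The only non-classical result we use is the existence of the perfect-fluid profile of \cite{SWZ1}, stated as Proposition \ref{P:SWZ}. We also follow the strategy that the same authors used for the defocusing wave equation \cite{SWZ2}. One builds an approximate solution to infinite order, handles resonances by meromorphic dependence on the exponent, and solves for the remainder backward in time. Modifying a self-similar tail to obtain asymptotic flatness is an idea used in \cite{GHJ}, although our implementation is different.

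\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We treat $G=0$ and $G>0$ together, since Section \ref{S:naked} needs the same construction. A reader interested only in Theorem \ref{T:main} can set $G=0$, $\bq=0$, $\mu=0$, and $N=L=1$ throughout.

\subsection{The reduced system}

We use the unknowns $h=\log\rho$, $y=(p+\Pi)/\rho$, $z$, and $\bu$. For $G>0$ all fields are radial and
\[
g=-N^2dt^2+L^2dr^2+r^2d\Omega^2,\qquad N=e^\mu,\qquad L=(1-2x\cdot\bq)^{-1/2},\qquad\bq=qx.
\]
Thus $r^3q$ is $G$ times the Hawking mass. The metric is smooth at the center if $\mu$ and $\bq$ are. Define
\begin{gather*}
\cE=\rho\big(1+(1+y)|\bu|^2\big),\qquad\bJ=\rho(1+y)u^0\bu,\qquad\cS=\rho\big(y+(1+y)|\bu|^2\big),\\
\bM=L^2(\bq+4\pi G\cS x),\qquad K=-4\pi GL\,x\cdot\bJ,\qquad f=\frac{\Pi+\lambda\Pi^2}{\tau_0\rho},\\
D=N^{-1}u^0\del_t+L^{-1}\bu\cdot\nabla,\qquad\theta=N^{-1}\del_tu^0+L^{-1}(\dv\bu+\bM\cdot\bu)+Ku^0.
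\end{gather*}
From now on $\nabla$ and $\dv$ are the Euclidean operators in $x$. The \emph{reduced system} is
\begin{subequations}\label{E:red}
\begin{align}
&Dh+(1+y)\theta=0,\label{E:h}\\
&(1+y)\big(D\bu+L^{-1}(u^0)^2\bM+Ku^0\bu\big)+(L^{-1}\nabla+\bu D)y+y(L^{-1}\nabla+\bu D)h=0,\label{E:u}\\
&Dy+(1+y)(c_s^2-y)\theta+f=0,\label{E:y}\\
&Dz+\frac{\kappa-y}{1+\kappa}\,\theta=0,\label{E:z}\\
&\del_t\bq+4\pi GNL^{-1}\bJ=0,\label{E:q}\\
&\nabla\mu=\bM.\label{E:mu}
\end{align}
\end{subequations}
For $G=0$, $\bq=0$, $\mu=0$, this is \eqref{E:MIS} in Minkowski space, with no symmetry assumed. By Assumption \ref{A:main}, as $\rho\to\infty$,
\begin{equation}\label{E:asym}
c_s^2=a+\frac b{1+y}+O(\rho^{-\epsilon}),\qquad f=O(\rho^{1/2}).
\end{equation}
Both have full expansions in powers of $\rho$, which may be differentiated in $(h,y,z)$.

\begin{lemma}\label{L:constraint}
Suppose that radial fields satisfy \eqref{E:h}, \eqref{E:u}, and \eqref{E:mu}. Let $C_1=\dv\bq-4\pi G\cE$, and let $C_2x$ be the left side of \eqref{E:q}. Then
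\begin{equation}\label{E:C}
\del_tC_1-(3+x\cdot\nabla)C_2=4\pi GNL\,(x\cdot\bJ)\,C_1.
\end{equation}
A radial solution of \eqref{E:red} with $C_1=0$ solves \eqref{E:MIS}--\eqref{E:Einstein}.
\end{lemma}

\begin{proof}
Multiply \eqref{E:h} by $\rho u^0$, take the scalar product of \eqref{E:u} with $\rho\bu/u^0$, and add. This gives
\[
N^{-1}\del_t\cE+L^{-1}(\dv\bJ+2\bM\cdot\bJ)+K(\cE+\cS)=0.
\]
The definition of $L$ gives $\bM+\nabla L/L=L^2\big(4\pi G(\cE+\cS)+C_1\big)x$. Using also \eqref{E:mu}, we find
\[
\del_t\cE+\dv(NL^{-1}\bJ)=-NL(x\cdot\bJ)C_1.
\]
The left side of \eqref{E:C} is $-4\pi G$ times the left side of this identity.

If \eqref{E:q} and \eqref{E:mu} hold, then $K=\del_tL/(NL)$ and $\bM=\nabla N/N$. So $\theta$ is the expansion of $u$, and \eqref{E:h}--\eqref{E:z} are \eqref{E:MIS}. The equations $C_1=0$, \eqref{E:q}, and \eqref{E:mu} are the $tt$, $tr$, and $rr$ components of \eqref{E:Einstein} in these coordinates \cite{Re}. The angular components follow from the contracted Bianchi identity.
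\end{proof}

Next we put the system in symmetric form. Let $\varpi=dy+y\,dh$ and $H=I-\bu\otimes\bu/(u^0)^2$. Up to terms without derivatives, \eqref{E:h}--\eqref{E:z} are equivalent to the vanishing of
\begin{gather*}
\frac{\varpi(D)}{(1+y)c_s^2}+\frac{\bu\cdot\del_t\bu}{Nu^0}+\frac{\dv\bu}L,\qquad
(1+y)HD\bu+\frac{\bu\,\varpi(\del_t)}{Nu^0}+\frac{\varpi(\nabla)}L,\\
Dh-\frac{\varpi(D)}{c_s^2},\qquad Dz-\frac{(\kappa-y)\,\varpi(D)}{(1+\kappa)(1+y)c_s^2}.
\end{gather*}
The first two expressions are symmetric in $(\varpi,d\bu)$. The last two are $D$ evaluated on two further one-forms, which complete $(\varpi,d\bu)$ to a basis. Multiply by $N$ and by the transpose of this change of basis. With $W=(h,y,z,\bu,\bq)$, equations \eqref{E:h}--\eqref{E:q} become
\begin{equation}\label{E:sym}
A^0(W)\del_tW+NL^{-1}A^i(W)\del_iW=NF(x,W).
\end{equation}
The matrices are symmetric and depend only on the fluid variables. On the $\bq$ block, $A^0$ is the identity and $A^i$ vanishes. On physical states $A^0$ is positive definite.

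\subsection{The profile}

Drop gravity, $f$, and the error term in \eqref{E:asym}. By \eqref{E:kappa}, $c_s^2=y$ when $y=\kappa$. So $y\equiv\kappa$ and $z\equiv0$ solve \eqref{E:y} and \eqref{E:z} \emph{whatever the expansion $\theta$ is}. The remaining equations are those of a perfect fluid with pressure $\kappa\rho$.

Put $c=\sqrt\kappa$. For radial flows write $\bu=\sinh\varphi\,x/r$ and $E=\sinh\varphi\,\del_t+\cosh\varphi\,\del_r$. The perfect-fluid equations then read
\begin{equation}\label{E:char}
(D\pm cE)\Big(\varphi\pm\frac{c\,h}{1+\kappa}\Big)\pm\frac{2c\sinh\varphi}r=0.
\end{equation}
For $t<0$ let $Z=r/|t|$, and look for solutions $\varphi=-\artanh V(Z)$, $h=-\beta\log|t|+\tilde h(Z)$. This gives
\begin{equation}\label{E:pair}
\begin{aligned}
&(Z-V)\tilde h'+\beta+(1+\kappa)\big((1-ZV)\varphi'-2V/Z\big)=0,\\
&(1+\kappa)(Z-V)\varphi'+\kappa\big((1-ZV)\tilde h'-\beta V\big)=0.
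\end{aligned}
\end{equation}
Eliminating $\tilde h'$ and writing $\beta=(1+\kappa)m$, we obtain
\begin{equation}\label{E:ODE}
Z\big[\kappa(1-ZV)^2-(Z-V)^2\big]V'=\kappa(1-V^2)\big[m(1-V^2)Z-2V(1-ZV)\big].
\end{equation}

\begin{proposition}[Shao, Wei, Zhang]\label{P:SWZ}
For every $\kappa\in(0,1)$ there are $m\in(0,\frac2{1+c})$ and a solution $V\in C^\infty([0,\infty))$ of \eqref{E:ODE} with the following properties: $|V|<1$; $V(Z)/Z$ is a smooth function of $Z^2$; $V(Z)<Z$ for $Z>0$; and $V'>0$ up to the first positive zero of the coefficient of $V'$.
\end{proposition}

This is \cite[Theorem 2.2, Lemma 2.1, and Section 3.1]{SWZ1} in three space dimensions, with $\ell=1/\kappa$ in the notation of that paper. We fix such a pair $(m,V)$. Equation \eqref{E:ODE} gives $V'(0)=m/3$. Since $\kappa<c$,
\[
0<\beta<\frac{2(1+\kappa)}{1+c}<2.
\]

\begin{lemma}\label{L:sonic}
The function $Z-V+c(1-ZV)$ is positive on $[0,\infty)$. The function $\Lambda=Z-V-c(1-ZV)$ has exactly one zero $Z_1$. This zero is simple and lies in $(0,1)$. With $V_1=V(Z_1)$,
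\[
V_1=\frac{mc}{2-m},\qquad Z_1=\frac{V_1+c}{1+cV_1}.
\]
\end{lemma}

\begin{proof}
For $Z\ge1$ we have $Z-V\ge|1-ZV|$ and $Z-V>0$, so both functions are positive. For $Z<1$ the first is positive because $1-ZV>0$. Since $\Lambda(0)<0$, a zero of $\Lambda$ exists in $(0,1)$.

On the curve $Z=(V+c)/(1+cV)$, the bracket on the right of \eqref{E:ODE} equals
\[
\frac{1-V^2}{1+cV}\big(m(V+c)-2V\big).
\]
It must vanish at a zero of $\Lambda$, which determines $V_1$ and $Z_1$. Suppose $\Lambda'(Z_1)=0$. Then the graph of $V$ is tangent to this curve, and by \eqref{E:ODE} the bracket vanishes to second order along the graph. This is impossible, because its zero along the curve is simple.
\end{proof}

The first equation in \eqref{E:pair} defines $\tilde h$ for $Z>0$. The second then holds, and it shows that $\tilde h$ is smooth and even at $Z=0$. To reach $t=0$, use $\xi=t/r$, $v=\tanh\varphi$, and $h=-\beta\log r+\hat h(\xi)$. The equations become
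\begin{equation}\label{E:xi}
\begin{aligned}
\big[(1-\xi v)^2-\kappa(v-\xi)^2\big]\varphi'&=\kappa\big[m(1-v^2)+2v(v-\xi)\big],\\
(1-\xi v)\hat h'&=\beta v-(1+\kappa)\big[(v-\xi)\varphi'+2v\big].
\end{aligned}
\end{equation}
For $|\xi|\le1$ we have $|v-\xi|\le1-\xi v$. So the coefficient of $\varphi'$ is at least $(1-\kappa)(1-|\xi|)^2$, and every solution extends smoothly to $-1<\xi<1$.

We have thus obtained the \emph{profile} $W_0=(h_0,\kappa,0,\bu_0,0)$. The fields $h_0+\beta\log R$ and $\bu_0$ are smooth and homogeneous of degree zero on $\mathbb H=\{t\le0\}\setminus\{(0,0)\}$. Let $D_0$ and $\theta_0$ denote $D$ and $\theta$ evaluated on $W_0$ in Minkowski space.

\subsection{The linearized equations}

Let $\cH^\sigma$ be the space of finite sums $\sum_j(\log R)^jF_j$, where the $F_j$ are smooth radial fields on $\mathbb H$, homogeneous of degree $\sigma$. Let $\mathcal L$ be the linearization at $(h_0,\bu_0)$ of \eqref{E:h}--\eqref{E:u} in Minkowski space, with $y=\kappa$.

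\begin{lemma}\label{L:onto}
For every $\sigma\in\R$, the following operators map $\cH^\sigma$ onto $\cH^{\sigma-1}$:
\begin{enumerate}
\item[(i)] $D_0+k\theta_0$, acting on scalars, for any constant $k$;
\item[(ii)] $\nabla$, from scalars to radial vector fields;
\item[(iii)] $\mathcal L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be one of these operators, and let $F$ be smooth, radial, and homogeneous of degree zero. It suffices to solve
\begin{equation}\label{E:mero}
P\big(R^\sigma U(\sigma)\big)=R^{\sigma-1}F
\end{equation}
with $U(\sigma)$ smooth, radial, homogeneous of degree zero, and meromorphic in $\sigma\in\mathbb C$. Indeed, the coefficient of $(\sigma-\sigma_0)^j$ in the Laurent expansion of $R^\sigma U(\sigma)$ lies in $\cH^{\sigma_0}$. By \eqref{E:mero}, $P$ maps it to $R^{\sigma_0-1}(\log R)^jF/j!$.

Equation \eqref{E:mero} is a linear ordinary differential equation on a quarter circle in the $(t,r)$ plane. We write it in the variable $Z$ for $t<0$, with $|t|^\sigma$ in place of $R^\sigma$. Near $t=0$ we use $\xi$ and $r^\sigma$. At the singular points we use the following form of the Frobenius method.

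Consider $\vartheta U'=A(\vartheta,\sigma)U+B(\vartheta,\sigma)$ near $\vartheta=0$, with $A$ and $B$ smooth in $\vartheta$ and entire in $\sigma$. Assume that $\det(j-A(0,\sigma))\not\equiv0$ for each integer $j\ge1$. Then every meromorphic solution $U_*(\sigma)$ of $A(0,\sigma)U_*+B(0,\sigma)=0$ is the value at $\vartheta=0$ of a smooth solution that is meromorphic in $\sigma$. This solution is unique for all but countably many $\sigma$.

To see this, determine the Taylor coefficients recursively. For $\sigma$ in a bounded set, choose an integer $J>\sup\|A\|$ and subtract the Taylor polynomial of degree $J-1$. The remainder $\vartheta^J\tilde U$ solves
\[
\tilde U(\vartheta)=\int_0^1s^{J-1}(A\tilde U+\tilde B)(s\vartheta)\,ds
\]
with a smooth $\tilde B$. This equation is solved by contraction, and so are the equations for the derivatives of $\tilde U$. At $Z=0$, uniqueness gives the parity that makes the solution smooth in $x$.

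(i) Up to a positive factor, the principal part is $(Z-V)U'-\sigma U$. We have $Z-V>0$ for $Z>0$, and $1-\xi v=1$ at $\xi=0$. So the only singular point is $Z=0$, where $Z-V\sim(1-m/3)Z$. There $A(0,\sigma)$ is a nonconstant affine function of $\sigma$, and the method applies.

(ii) The only singular point is $\xi=0$, where the operator is $\sigma U-\xi U'$. The method applies there. Near $Z=0$ the equation says that $U'$ is a given odd function.

(iii) Use the unknowns $(\delta h,\delta\varphi)$. By \eqref{E:char} and Lemma \ref{L:sonic}, the singular points are $Z=0$ and $Z=Z_1$. At $Z=0$, solving for the derivatives gives $A(0,\sigma)=\operatorname{diag}(0,-2)$ and $B(0,\sigma)=0$. So the solutions smooth at $0$ include a meromorphic family $U^0_p+\alpha_0U^0$, where $U^0$ solves the homogeneous equation with $\delta h(0)=1$.

Near $Z_1$ use $w_\pm=\delta\varphi\pm c\,\delta h/(1+\kappa)$. By \eqref{E:char}, the equations are
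\[
\big[Z-V\pm c(1-ZV)\big]w_\pm'-\sigma(1\mp cV)w_\pm+(\text{linear terms in $w_+,w_-$})=F_\pm,
\]
where the omitted coefficients are smooth and independent of $\sigma$. With $\vartheta=Z-Z_1$, the first row of $A(0,\sigma)$ and the first entry of $B(0,\sigma)$ vanish. The second diagonal entry of $A(0,\sigma)$ is affine in $\sigma$, with slope $(1+cV_1)/\Lambda'(Z_1)\ne0$. So the solutions smooth across $Z_1$ include a meromorphic family $U_p^1+\alpha_1U^1$, where $U^1$ solves the homogeneous equation with $w_+(Z_1)=1$. These solutions extend up to $t=0$.

By Cramer's rule, the two families can be matched at $Z_1/2$ with meromorphic $\alpha_0,\alpha_1$, unless $\det(U^0,U^1)$ vanishes identically in $\sigma$. Suppose it does. Then for arbitrarily negative real $\sigma$ there is a nonzero solution of $\mathcal LU=0$, homogeneous of degree $\sigma$ and smooth in the cone $r\le Z_1|t|$.

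Now $\mathcal L$ is symmetric hyperbolic. In this cone its leading coefficients are homogeneous of degree $0$, and the others of degree $-1$. The boundary of the cone moves inward at the speed $(V_1+c)/(1+cV_1)$, which is the largest inward characteristic speed there. So no energy enters the cone. The energy inequality gives, with $C_0$ independent of $\sigma$,
\[
|t|^{\sigma+3/2}\|U(-1)\|_{L^2(r\le Z_1)}=\|U(t)\|_{L^2(r\le Z_1|t|)}\le C|t|^{-C_0}\|U(-1)\|_{L^2(r\le Z_1)}
\]
for $-1\le t<0$. This is impossible for $\sigma<-C_0-\frac32$.
\end{proof}

\subsection{A solution to infinite order}

Set $\delta=\min(\epsilon\beta,1-\beta/2)$. It is positive because $\beta<2$. A \emph{formal series} is a sum of terms in spaces $\cH^{\sigma_j}$ with $\sigma_j\uparrow\infty$. Its \emph{order} is the smallest $\sigma_j$ that occurs.

\begin{proposition}\label{P:formal}
There are smooth radial fields $(\Wf,\mu^{\rm f})$, defined near the origin in $\mathbb H$, for which $C_1$ and the errors in \eqref{E:red} are flat at the origin. The quantities
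\[
h-h_0,\qquad y-\kappa,\qquad z,\qquad\bu-\bu_0,\qquad\mu,\qquad R^2q
\]
are $O(R^{\delta/2})$, and their derivatives of order $k$ are $O(R^{\delta/2-k})$. If $G=0$, then $q=\mu=0$.
\end{proposition}

\begin{proof}
We first work with formal series. Let $S=t\del_t+x\cdot\nabla$. We replace the two equations $C_1=0$ and $C_2=0$ by the single equation $C_1+tC_2=0$, that is,
\begin{equation}\label{E:S}
(S+3)q=4\pi G\big(\cE-tNL^{-1}\,x\cdot\bJ/r^2\big).
\end{equation}
The scalar $x\cdot\bJ/r^2$ is smooth, since $\bJ$ is a smooth radial vector field.

Say that a correction has \emph{level} $\sigma$ if $\delta h,\delta y,\delta z,\delta\bu,\delta\mu\in\cH^\sigma$ and $\delta q\in\cH^{\sigma-2}$. Say that an error has level $\sigma$ if its components in \eqref{E:h}--\eqref{E:z} and \eqref{E:mu} lie in $\cH^{\sigma-1}$, and its component in \eqref{E:S} lies in $\cH^{\sigma-2}$.

Start from $W_0$ with $\mu=0$, and recall that $e^{\gamma h_0}\in\cH^{-\gamma\beta}$. By \eqref{E:asym}, the remainder in $c_s^2$ produces errors of level at least $\epsilon\beta$. The term $f$ produces errors of level at least $1-\beta/2$. The terms containing $G$ produce errors of level at least $2-\beta$. All these levels are at least $\delta$.

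Suppose that the current approximation differs from $W_0$ by terms of level at least $\delta$. Add a correction of level $\sigma\ge\delta$. Modulo terms of level at least $\sigma+\delta$, the errors in \eqref{E:S}, \eqref{E:mu}, \eqref{E:y}, \eqref{E:z}, and \eqref{E:h}--\eqref{E:u} change, respectively, by
\begin{gather*}
(S+3)\delta q,\qquad\nabla\delta\mu-x\,\delta q,\qquad\big(D_0-(1+2\kappa-a)\theta_0\big)\delta y,\\
D_0\delta z-\frac{\theta_0\,\delta y}{1+\kappa},\qquad\mathcal L(\delta h,\delta\bu)+(\text{terms linear in }\delta q,\delta\mu,\delta y).
\end{gather*}
Here we used that the coefficients of $\theta$ in \eqref{E:y} and \eqref{E:z} vanish on the profile at leading order.

This system is triangular. On $\cH^{\sigma-2}$, the operator $S+3$ is $\sigma+1$ plus a locally nilpotent operator, so it is invertible. The other diagonal operators are onto by Lemma \ref{L:onto}. Hence the error of lowest level can be removed. Finitely many such steps raise the lowest level by $\delta$. In the limit we obtain a formal solution of \eqref{E:h}--\eqref{E:z}, \eqref{E:mu}, and \eqref{E:S}. If $G=0$, we take $\delta q=\delta\mu=0$ at every step.

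The identity \eqref{E:C} is algebraic, so it holds for formal series. Inserting $C_1=-tC_2$ gives
\[
(S+4)C_2=4\pi GNL\,t\,(x\cdot\bJ)\,C_2.
\]
The factor on the right has order at least $2-\beta>0$. So $S+4$ annihilates the leading term of $C_2$. But $C_2$ has order greater than $-3$, and $S+4$ is injective on such terms. Therefore $C_2=C_1=0$.

Finally, multiply the terms of the series by cutoffs in $R$ with rapidly shrinking supports, and sum. As in Borel's lemma, this gives smooth fields with the formal series as their asymptotic expansions, together with all derivatives. By \eqref{E:asym} their errors are flat. The exponent $\delta/2$ absorbs the logarithms.
\end{proof}

\subsection{Exact solutions}

Fix an equilibrium state $\overline W$, that is, a constant physical state with $\Pi=0$, $\bu=0$, and $\bq=0$. If $G>0$, we replace $G$ in the reduced system by $G\chi(r)$, where $\chi$ has compact support and equals one near the origin. We will only use the solution where $\chi=1$.

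A \emph{final state} is a smooth admissible field $W_\sharp$ on $\R^3\setminus\{0\}$ such that $W_\sharp-\Wf(0,\cdot)$ is flat at $x=0$ and $W_\sharp=\overline W$ outside a ball. If $G=0$, we require $\bq=0$ and impose no symmetry. If $G>0$, we require that $W_\sharp$ be radial, with $2x\cdot\bq<1$.

\begin{proposition}\label{P:exact}
For every final state there are $T>0$ and a smooth admissible solution $(W,\mu)$ of \eqref{E:red} on $([-T,0]\times\R^3)\setminus\{(0,0)\}$ with $W(0,\cdot)=W_\sharp$. The differences $W-\Wf$ and $\mu-\mu^{\rm f}$ are flat at the origin, and $W=\overline W$ outside a fixed ball. If $G=0$, then $\bq=0$ and $\mu=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate solution.} Extend $(\Wf,\mu^{\rm f})$ to $\mathbb H$ by cutting off to $(\overline W,0)$. If $G>0$ and $W-\Wf$ is radial and flat at the origin, define
\[
\mu[W](t,x)=\mu^{\rm f}(t,x)+\int_0^1x\cdot\big(\bM(W)-\nabla\mu^{\rm f}\big)(t,sx)\,ds.
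\]
The field in the integrand is smooth on the closed half-space and flat at the origin. Hence so is $\mu[W]-\mu^{\rm f}$. By radial symmetry, $\nabla\mu[W]=\bM(W)$. If $G=0$, set $\mu[W]=0$.

Equation \eqref{E:sym} with $\mu=\mu[W]$ determines recursively the time derivatives $W^{(j)}(x)$, at $t=0$ and $x\ne0$, of any solution with $W^{(0)}=W_\sharp$. The coefficients in this recursion grow at most like powers of $1/r$, and $\Wf$ satisfies it up to flat errors. By induction, $W^{(j)}-\del_t^j\Wf(0,\cdot)$ is smooth on $\R^3$ and flat at $x=0$. These differences are supported in a fixed ball, because $\overline W$ solves \eqref{E:sym} for any $N$ where $G\chi=0$.

By Borel's lemma, they are the time derivatives at $t=0$ of a smooth compactly supported field, which is flat at the origin. Add this field to $\Wf$ to obtain $\Wa$, and set $\mu^{\rm a}=\mu[\Wa]$. The error of $(\Wa,\mu^{\rm a})$ in \eqref{E:sym} is smooth up to the origin, has compact support in $x$, and vanishes to infinite order on all of $\{t=0\}$. So it is $O(|t|^\infty)$ in every $H^k(\R^3)$.

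Write $W=(W',\bq)$, where $W'$ collects the fluid variables. For small $|t|$, the field $\Wa$ is admissible and $A^0(\Wa)$ is uniformly positive. Also $y,z,\bu$ are bounded and $N\asymp L\asymp1$. On any fixed ball,
\begin{equation}\label{E:bounds}
\rho\lesssim R^{-2},\qquad|\del^kW'|\lesssim R^{-k}\quad(k\ge1),\qquad|\del^k\bq|\lesssim R^{-1-k}\quad(k\ge0).
\end{equation}
In particular $f$, $\bM$, and $K$ are $O(R^{-1})$. By \eqref{E:asym}, the matrices $A^0,A^i$ and their derivatives with respect to $W$ are bounded in a uniform neighborhood of the range of $\Wa$.

\emph{Step 2: the remainder.} We look for $W=\Wa+U$ and $\mu=\mu^{\rm a}+\nu$, where $U=(U',U'')$ and
\[
\nu(t,x)=-\int_1^\infty x\cdot\big(\bM(W)-\bM(\Wa)\big)(t,sx)\,ds.
\]
Then $\nabla\nu=\bM(W)-\bM(\Wa)$, so \eqref{E:mu} holds. Equation \eqref{E:sym} becomes
\begin{equation}\label{E:U}
\begin{gathered}
A^0(W)\del_tU+NL^{-1}A^i(W)\del_iU=\Phi(W,\mu),\\
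\Phi(W,\mu):=NF(x,W)-A^0(W)\del_t\Wa-NL^{-1}A^i(W)\del_i\Wa.
\end{gathered}
\end{equation}
By Step 1, $\Phi(\Wa,\mu^{\rm a})=O(|t|^\infty)$.

Take $t_j\uparrow0$ and solve \eqref{E:U} backward from $U(t_j)=0$. The standard iteration in $H^3$ \cite{Ka} gives a smooth local solution, which continues as long as its $H^3$ norm is bounded and $W$ stays uniformly admissible. The nonlocal term does not affect the iteration, since $\nu$ is one derivative smoother than $U$. For $G>0$ the iteration preserves radial symmetry. By finite speed of propagation, $U$ and $\nu$ are supported in a fixed ball.

Let $\mathcal N_k(t)$ be the square root of the usual $H^k$ energy defined by $A^0(W)$, with the $\bq$ block multiplied by $t^2$. Thus
\[
\mathcal N_k\asymp\|U'\|_{H^k}+|t|\,\|U''\|_{H^k}.
\]
Assume for the moment that
\begin{equation}\label{E:boot}
\mathcal N_3(t)\le|t|^J,
\end{equation}
with $J\ge10$ to be fixed. Then $U$, $\nu$, and their first derivatives are $O(|t|^5)$. So the first derivatives of the coefficients on the left of \eqref{E:U} are $O(1/|t|)$. Let $(\Psi',\Psi'')=\Phi(W,\mu)-\Phi(\Wa,\mu^{\rm a})$. The mean value theorem and \eqref{E:bounds} give
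\begin{equation}\label{E:Psi}
\begin{gathered}
|\Psi'|\lesssim\frac{|U'|+|\nu|}R+|U''|,\qquad|\Psi''|\lesssim\frac{|U'|+|\nu|}{R^2}+\frac{|U''|}R,\\
|\nabla\nu|\lesssim\frac{|U'|}R+|U''|.
\end{gathered}
\end{equation}
By Hardy's inequality, $\|\nu/R\|_{L^2}\le2\|\nabla\nu\|_{L^2}\lesssim\mathcal N_0/|t|$. Therefore
\[
\|\Psi'\|_{L^2}+|t|\,\|\Psi''\|_{L^2}\lesssim\mathcal N_0/|t|.
\]

Now apply $k$ spatial derivatives to \eqref{E:U}, and sort the resulting terms.
\begin{itemize}
\item Terms that are linear in $U$ and contain $k$ derivatives of it have the coefficients estimated in \eqref{E:Psi}, or a first derivative of the principal coefficients. They contribute $O(\mathcal N_k/|t|)$.
\item The other linear terms, including those with $\nu$ when $k\ge1$, are bounded by a power of $1/|t|$ times $\mathcal N_{k-1}$.
\item By Moser's inequalities, the nonlinear terms are bounded by a power of $1/|t|$ times $\mathcal N_3\mathcal N_k$.
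\end{itemize}
With $\mathcal N_{-1}=0$, and with constants independent of $j$ and $J$, we obtain
\begin{equation}\label{E:energy}
-\frac{d\mathcal N_k}{dt}\le\frac{C_k}{|t|}\mathcal N_k+C_k|t|^{-C_k}\big(\mathcal N_{k-1}+\mathcal N_3\mathcal N_k\big)+O(|t|^\infty).
\end{equation}

Choose $J\ge\max(10,C_0,\dots,C_3)$. For $k\le3$, \eqref{E:boot} lets us absorb the nonlinear term in the first term on the right. The integrating factor is a power of $|t|$, and $\mathcal N_k(t_j)=0$. Induction on $k$ therefore gives $\mathcal N_k=O(|t|^\infty)$ for $k\le3$, uniformly in $j$. This improves \eqref{E:boot} on $[-T,t_j]$, for a small $T$ independent of $j$. So the solutions exist on that interval.

Since $\mathcal N_3=O(|t|^\infty)$, the nonlinear term can now be absorbed for every $k$. Hence $\mathcal N_k=O(|t|^\infty)$ for all $k$, uniformly in $j$. The equations give the same bound for the time derivatives. A subsequence converges to a smooth solution $(U,\nu)$ on $[-T,0)\times\R^3$. It extends smoothly to $t=0$ and vanishes there to infinite order.
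\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $G=0$, and let $\overline W$ be the given equilibrium. By Proposition \ref{P:formal}, as $r\to0$ the state $\Wf(0,r)$ has $\rho\to\infty$, $y\to\kappa$, and $z\to0$. So it lies in $\cP_\infty$ for small $r$. The set $\cP_\infty$ is open and connected. We can therefore choose a final state that equals $\Wf(0,\cdot)$ near $x=0$ and equals $\overline W$ for $|x|\ge R_0/2$.

Apply Proposition \ref{P:exact}, with $T<R_0/2$. Property 1) follows from causality. Near the origin, $\rho\asymp e^{h_0}\asymp R^{-\beta}$, $y\to\kappa$, and $z\to0$. Since $n=e^z\rho^{1/(1+\kappa)}$ and $\Pi/\rho=y-p/\rho$, property 2) follows from (A1) and \eqref{E:asym}. Property 3) holds near the origin by 2) and the boundedness of $\bu_0$. Elsewhere it holds by compactness.
\end{proof}

\section{Naked singularities}\label{S:naked}

In this section $G>0$ and the fluid is \eqref{E:power}. The variable $z$ decouples, and we ignore it. To prove Theorem \ref{T:naked} we continue the solution past $t=0$, up to and slightly beyond the future light cone of the singular point.

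\subsection{The profile near the future light cone}

Call a pair $(m',\varphi^0)\in(0,\infty)\times\R$ \emph{good} if the solution of the first equation in \eqref{E:xi}, with $m'$ in place of $m$ and $\varphi(0)=\varphi^0$, is bounded above on $[0,1)$. In that case $1-\xi v$ is bounded below by a positive constant, so $\varphi'$ is bounded. Hence $\varphi$ and $\hat h$ extend smoothly past $\xi=1$, where $\beta$ is replaced by $(1+\kappa)m'$.

\begin{lemma}\label{L:good}
The pair $(m,\varphi(0))$ of the profile is good. For every $m_\infty>m$, it can be joined by a smooth path of good pairs to a pair with first entry $m_\infty$.
\end{lemma}

\begin{proof}
Let $\xi_1=-1/Z_1$. For $\xi_1\le\xi<1$ set
\[
k=\frac{1-v}{1-\xi},\qquad j=1-k,\qquad w=1+v=2-k(1-\xi).
\]
Then $1-\xi v=(1-\xi)(w-j)$ and $v-\xi=(1-\xi)j$. For $\xi>\xi_1$, \eqref{E:xi} becomes
\begin{equation}\label{E:k}
\frac{v'}k=\frac{\kappa w\big[mkw+2j(w-1)\big]}{(w-j)^2-\kappa j^2},\qquad
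(1-\xi)\frac{k'}k=1-\frac{v'}k=\frac{Q(w,k)}{(w-j)^2-\kappa j^2},
\end{equation}
where
\[
Q(w,k)=(1-\kappa)(w-j)^2+\kappa\big((2-m)k-1\big)w^2.
\]
The denominator is positive on $(\xi_1,1)$, by Lemma \ref{L:sonic} and the remark after \eqref{E:xi}.

At $\xi_1$, Lemma \ref{L:sonic} gives the values
\[
k_1=\frac{2c}{(2-m)(1+c)},\qquad w_1=(1+c)j_1=1-V_1.
\]
Consequently
\[
Q(w,k_1)=(1-\kappa)\Big[(w-j_1)^2-\frac{c^2w^2}{(1+c)^2}\Big]>0\qquad\text{for }w>w_1.
\]
If $k=k_1$ at some $\xi>\xi_1$, then $w>w_1$ there, and so $k'>0$. Moreover $v'(\xi_1)=-Z_1^2V'(Z_1)\le0$ by Proposition \ref{P:SWZ}, so $k'(\xi_1)>0$. Hence $k>k_1$ on $(\xi_1,1)$.

For large $k$, the first formula in \eqref{E:k} gives $v'/k=O(1/k)$, uniformly in $w\in(0,2)$. For $k$ in a bounded subset of $[k_1,\infty)$, we have $w\to2$ as $\xi\to1$, and $Q(2,k)\ge Q(2,k_1)>0$. So $(1-\xi)k'/k\ge c_0>0$ near $\xi=1$, and $k\gtrsim(1-\xi)^{-c_0}$. It follows that
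\[
\frac d{d\xi}\log(1-v)=-\frac{v'}{k(1-\xi)}=O\big((1-\xi)^{c_0-1}\big).
\]
This is integrable, so $v$ stays away from $1$. The profile's pair is therefore good.

Solutions with the same $m$ do not cross, so lowering $\varphi^0$ keeps the pair good. If $m'\le m_\infty$, then $\varphi'\le\kappa(m_\infty+4)/(1-\kappa)$ as long as $v\le0$ and $0\le\xi<1$. So all pairs with $m'\le m_\infty$ and $\varphi^0$ sufficiently negative are good. To build the path, first lower $\varphi^0$ and then raise $m'$.
\end{proof}

We choose $(1+\kappa)m_\infty=1+2/\alpha\ge5$. Parametrize the path as $(m(s),\varphi^0(s))$, $s\in\R$, constant for $s\le0$ and for $s\ge1$. By compactness there is $\xi_*>1$ such that all the corresponding solutions of \eqref{E:xi} exist on $[0,\xi_*]$, with $1-\xi v>c|v-\xi|$.

\subsection{The interior and the data at $t=0$}

Near $x=0$, take the fluid part of the final state from $\Wf(0,\cdot)$, and define
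\begin{equation}\label{E:mass}
q=4\pi G\,r^{-3}\int_0^r\cE\,s^2\,ds.
\end{equation}
Since $C_1$ is flat for $\Wf$ and $r^3q^{\rm f}\to0$, this $q$ differs from $q^{\rm f}(0,\cdot)$ by a flat function. Extend these fields to a final state and apply Proposition \ref{P:exact}. For each small $r>0$, \eqref{E:C} is a linear homogeneous ordinary differential equation in $t$ for $C_1$, with $C_1=0$ at $t=0$. So $C_1=0$. By Lemma \ref{L:constraint}, we obtain a solution of \eqref{E:MIS}--\eqref{E:Einstein} on $\{-T\le t\le0,\ r<r_0\}\setminus\{(0,0)\}$ for some $r_0>0$. We call it the \emph{interior solution}.

Let $\eps>0$ and $r_1<r_0/2$ be small. We define new data at $t=0$. For $r\le r_1$, keep those of the interior solution. On $[r_1,2r_1]$, interpolate $(h,y,\varphi)$ to the values of the profile, using a cutoff function of $r/r_1$. For $r\ge2r_1$, set
\[
y=\kappa,\qquad\varphi=\varphi^0(s),\qquad r\del_rh=-(1+\kappa)m(s),\qquad\text{where }s=\eps\log\frac r{2r_1}.
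\]
Define $q$ by \eqref{E:mass}. Let $\mathring\rho=e^{\mathring h}$ be the resulting density, and put
\[
\omega(r)=r\mathring\rho^{\,\alpha}+r^2\mathring\rho+\frac1r\int_0^r\mathring\rho\,s^2\,ds.
\]
This weight measures the size of relaxation and gravity at scale $r$. It satisfies $|(r\del_r)^k\omega|\le C_k\omega$.

For $r\le2r_1$ we have $\omega\lesssim r^{1-\beta/2}$. Over the next $1/\eps$ units of $\log r$, $\omega$ grows by at most a factor depending on $\eps$. After that it decays like $1/r$, by the choice of $m_\infty$. Thus, for fixed $\eps$,
\begin{equation}\label{E:omega}
\sup\omega+\int_0^\infty\omega\,\frac{dr}r\to0\qquad\text{as }r_1\to0.
\end{equation}
At infinity, $\mathring\rho=O(r^{-5})$, $L-1=O(r^{-1})$, and $K=O(r^{-4})$, with corresponding bounds on derivatives. So the data are asymptotically flat and have finite mass.

\subsection{The exterior}

\begin{lemma}\label{L:exterior}
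If $\eps$ and then $r_1$ are chosen small enough, these data have a smooth admissible development in $\mathcal W=\{r>0,\ 0\le t\le\xi_*r\}$. In $\mathcal W$ the velocity is bounded, $\rho\asymp\mathring\rho$, and $N$ and $L$ are as close to $1$ as we wish. Moreover,
\begin{equation}\label{E:integrable}
\int_0^\infty\sup_{0\le t\le\xi_*r}\big|\del_t(L/N)\big|\,dr<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates $\xi=t/r$ and $\ell=\log r$, so that $r\del_t=\del_\xi$ and $r\del_r=\del_\ell-\xi\del_\xi$. Take as unknowns $Y=(h-\mathring h,y,\varphi)$ and $X=r^2q/\omega$. Normalize $\mu$ to vanish at infinity. With $M=\bM\cdot x/r$, equations \eqref{E:q} and \eqref{E:mu} become
\begin{equation}\label{E:Xmu}
\del_\xi X=-\frac{4\pi GNr}{L\omega}\,x\cdot\bJ,\qquad\mu(\xi,\ell)=-\int_\ell^\infty(rM)(\xi e^{\ell-\ell'},\ell')\,d\ell'.
\end{equation}
The right side of the first equation is a smooth function of $(Y,X,\mu)$, uniformly in $\ell$. Each of $rM$, $rK$, $rf$, and $L-1$ is $\omega$ times such a function.

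The formula for $\mu$ involves only earlier values of $\xi$. It bounds $\mu$ in $C^k$ by the $C^k$ norm of $(Y,X)$, with no loss of derivatives and with the small factor $\int\omega\,d\ell$. The same is true for differences.

Multiply \eqref{E:h}--\eqref{E:y} by $r$. The result is a system for $Y$ with $\xi$ as time. Its coefficients are uniformly smooth, and it differs from the Minkowski system with $f=0$ by terms of size $\omega+|\mu|$. Its three characteristic speeds $dr/dt$ are close to $v$ and $(v\pm c)/(1\pm cv)$. So it is strictly hyperbolic with respect to $\xi$ wherever $1-\xi v-c|v-\xi|$ is bounded below by a positive constant and $y$ is near $\kappa$.

Let $Y^{\rm m}(\xi,\ell)=(\hat h,\kappa,\varphi)$, where $(\hat h,\varphi)$ solves \eqref{E:xi} with $\hat h(0)=0$ and with the good pair assigned to the radius $e^\ell$. For $r\le2r_1$ this is the pair of the profile. The function $Y^{\rm m}$ is bounded in every $C^k([0,\xi_*]\times\R)$, independently of $\eps$ and $r_1$. It satisfies the Minkowski system with $f=0$, and it takes the data, up to errors of size $O(\eps+r_1^{\delta/2})$ in every $C^k$.

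We now use the classical $C^k$ theory of strictly hyperbolic systems in one space dimension, by integration along characteristics \cite{LY}. The nonlocal term is covered by the bounds just stated. There is a smooth local solution, and it continues as long as $Y$ is $C^1$-close to $Y^{\rm m}$ and $X$ is bounded in $C^1$. Higher derivatives satisfy linear Gronwall inequalities.

While $\|Y-Y^{\rm m}\|_{C^1}$ is below a small fixed constant, \eqref{E:Xmu} bounds $X$ in $C^1$. Gronwall's inequality on $[0,\xi_*]$ then gives
\[
\|Y-Y^{\rm m}\|_{C^1}\le C\Big(\eps+r_1^{\delta/2}+\sup\omega+\int_0^\infty\omega\,\frac{dr}r\Big),
\]
with $C$ independent of $\eps$ and $r_1$. By \eqref{E:omega}, the right side can be made arbitrarily small. So the solution exists up to $\xi=\xi_*$. It is admissible because $y$ is close to $\kappa$. The constraint $C_1=0$ propagates from $t=0$ by \eqref{E:C}.

Finally,
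\[
|\del_tL|\lesssim\frac\omega r,\qquad|\del_t\mu|\lesssim\int_r^\infty\frac{\omega(s)}{s^2}\,ds.
\]
Both bounds are integrable in $r$, which gives \eqref{E:integrable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:naked}]
The interior and exterior solutions have the same data for $0<r<r_1$. Reparametrize the interior time coordinate so that the two lapses have the same Taylor series in $t$ at $(t,r)=(0,r_1/2)$. The reduced system then determines all time derivatives on $\{t=0,\ 0<r<r_1\}$ from the data. So the two solutions join smoothly.

Let $\Sigma=\{t=-\eta\psi(r)\}$. Here $\psi\ge0$ is a cutoff that equals one near $r=0$ and is supported in $r<r_1$, and $\eta>0$ is small. Then $\Sigma$ is spacelike and avoids the singular point. The data induced on it are smooth, admissible, and asymptotically flat.

Radial null curves satisfy $dt/dr=\pm L/N$. We may assume $L/N<(1+\xi_*)/2$ in $\mathcal W$. Then the outgoing ray from a point $(0,r')$ stays in $\mathcal W$ and reaches $r=\infty$. By \eqref{E:integrable}, the time separation between two such rays changes by at most a fixed factor over all $r$. So as $r'\to0$ the rays converge uniformly to a null curve $t=t_{\mathcal C}(r)$ in $\mathcal W$, with $t_{\mathcal C}(0)=0$. This curve generates $\mathcal C$.

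Let $\mathcal U$ be the set of points on or above $\Sigma$ with $t<t_{\mathcal C}(r)$. Along a past-directed causal curve in $\mathcal U$, $t$ decreases, $|dr/dt|$ is bounded, and the curve stays below any outgoing ray that lies above its starting point. So it remains in a compact subset of $\mathcal U$ until it meets $\Sigma$. Thus $\mathcal U$ is globally hyperbolic, with Cauchy surface $\Sigma$.

The solution is smooth in $\mathcal W$, hence across $\mathcal C$ for $r>0$. No sphere is trapped, because $g(dr,dr)=L^{-2}>0$. This proves 2). Along the center, $N\asymp1$, $\rho\asymp|t|^{-\beta}$, and $y\to\kappa$. Also
\[
\operatorname{Ric}_{\alpha\beta}\operatorname{Ric}^{\alpha\beta}=(8\pi G)^2\rho^2(1+3y^2).
\]
This proves 1).

Let $\gamma$ be an affinely parametrized radial null geodesic in $\mathcal W$. Raychaudhuri's equation $\ddot r=-4\pi Gr\,T(\dot\gamma,\dot\gamma)$ gives
\[
\Big|\frac{d\log|\dot r|}{dr}\Big|\lesssim r\rho\lesssim\frac\omega r.
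\]
By \eqref{E:omega}, $|\dot r|$ changes by at most a fixed factor along $\gamma$.

Fix an outgoing ray $\Gamma$ from a point $(0,r')$, with affine tangent $k_+$. An ingoing radial null field $k_-$ is parallel along $\Gamma$ exactly when
\[
g(k_+,k_-)=-2L^2\,k_+(r)\,|k_-(r)|
\]
is constant. So $|k_-(r)|\asymp1$ along $\Gamma$, and therefore $|\dot r|\asymp1$ along all the ingoing geodesics. The time separation between $\Gamma$ and $\mathcal C$ is bounded. Each of these geodesics therefore meets $\mathcal C$ after a bounded decrease of $r$. Their affine lengths in $\mathcal U$ are thus uniformly bounded.

Suppose that one of them could be prolonged, in a globally hyperbolic extension with Cauchy surface $\Sigma$, to a point $P$ at the end of its parameter interval in $\mathcal U$. The outgoing rays emitted from the center at times $t\uparrow0$ cross $\{t=0\}$ at radii tending to zero. So they meet the geodesic before $P$. The central world line would then lie in the compact set $J^-(P)\cap J^+(\Sigma)$. This contradicts the blow-up of curvature in 1), and proves 3).
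\end{proof}

\begin{thebibliography}{99}

\bibitem{Alford} M. G. Alford, L. Bovard, M. Hanauske, L. Rezzolla, K. Schwenzer, \emph{Viscous dissipation and heat conduction in binary neutron-star mergers}, Phys. Rev. Lett. 120 (2018), 041101.

\bibitem{Ba} J. B\"arlin, \emph{Formation of singularities in solutions to nonlinear hyperbolic systems with general sources}, Nonlinear Anal. Real World Appl. 73 (2023).

\bibitem{Be} F. S. Bemfica, \emph{Finite-time gradient blow-up and shock formation in Israel-Stewart theory: bulk, shear, and diffusion regimes}, arXiv:2508.04717.

\bibitem{BDN} F. S. Bemfica, M. M. Disconzi, J. Noronha, \emph{Causality of the Einstein-Israel-Stewart theory with bulk viscosity}, Phys. Rev. Lett. 122 (2019), 221602.

\bibitem{Bi} A. Biasi, \emph{Self-similar solutions to the compressible Euler equations and their instabilities}, arXiv:2104.05728.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi 13 (2025).

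\bibitem{CLZ} G.-Q. G. Chen, L. Liu, S. Zhu, \emph{Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations}, arXiv:2603.10141.

\bibitem{Ch} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. 16 (1999), A23--A35.

\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.

\bibitem{CSBDN} I. Cordeiro, E. Speranza, F. S. Bemfica, M. M. Disconzi, J. Noronha, \emph{Nonlinear causality and strong hyperbolicity of Einstein-Israel-Stewart theories of transient relativistic fluid dynamics}, arXiv:2607.05639.

\bibitem{DNMR} G. S. Denicol, H. Niemi, E. Moln\'ar, D. H. Rischke, \emph{Derivation of transient relativistic fluid dynamics from the Boltzmann equation}, Phys. Rev. D 85 (2012), 114047.

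\bibitem{DHR} M. M. Disconzi, V. Hoang, M. Radosz, \emph{Breakdown of smooth solutions to the M\"uller-Israel-Stewart equations of relativistic viscous fluids}, Lett. Math. Phys. 113 (2023); arXiv:2008.03841.

\bibitem{Ga} L. Gavassino et al., \emph{Acausality-driven instabilities in transient relativistic viscous hydrodynamics}, arXiv:2508.04918.

\bibitem{GHJ} Y. Guo, M. Had\v zi\'c, J. Jang, \emph{Naked singularities in the Einstein-Euler system}, Ann. PDE 9 (2023); arXiv:2112.10826.

\bibitem{HS} M. P. Heller, M. Spali\'nski, \emph{Hydrodynamics beyond the gradient expansion: resurgence and resummation}, Phys. Rev. Lett. 115 (2015), 072501.

\bibitem{IS} W. Israel, J. M. Stewart, \emph{Transient relativistic thermodynamics and kinetic theory}, Ann. Phys. 118 (1979), 341--372.

\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975), 181--205.

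\bibitem{LY} T.-T. Li, W.-C. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022), 567--778 and 779--889.

\bibitem{Mu} I. M\"uller, \emph{Zum Paradoxon der W\"armeleitungstheorie}, Z. Phys. 198 (1967), 329--344.

\bibitem{Re} A. D. Rendall, \emph{Partial Differential Equations in General Relativity}, Oxford University Press, 2008.

\bibitem{RZ} L. Rezzolla, O. Zanotti, \emph{Relativistic Hydrodynamics}, Oxford University Press, 2013.

\bibitem{RSR} I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution}, Ann. of Math. 198 (2023), 231--391.

\bibitem{SWZ1} F. Shao, D. Wei, Z. Zhang, \emph{Self-similar imploding solutions of the relativistic Euler equations}, arXiv:2403.11471.

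\bibitem{SWZ2} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

\end{thebibliography}

\end{document}
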